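\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,a4wide}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem*{Corollaryx}{Corollary}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Picard Schemes below the Severi Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
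 We prove that a minimal surface of general type with
 $K^2\leq(4-\eps)\chi$ has a reduced Picard scheme as soon as the
 characteristic $p$ exceeds an explicit bound that depends on $\eps$
 alone. In the same range, the N\'eron--Severi group has no
 $p$-torsion and Kodaira vanishing holds.
 The main tool is an inequality of Noether type for Gorenstein
 surfaces that need not be normal.
 Examples show that the constant $4$ is optimal.
\end{abstract}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section*{Introduction}

Igusa \cite{ig} and Serre \cite{se} discovered that the Picard scheme
of a smooth projective surface $X$ can be non-reduced. Equivalently,
$h^1(\OO_X)$ can exceed the dimension of the Albanese variety.
This happens for surfaces of general type in arbitrarily large
characteristic. The problem we address is to locate such surfaces in
the geography: how small can $K^2/\chi$ be for them?

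The closest earlier results are due to Liedtke.
Surfaces on the Noether line $K^2=2p_g-4$ have reduced Picard schemes
\cite{l1}. So do surfaces with $K^2=1$ in characteristic $p\geq7$
\cite{l2}, \cite{l3}, whereas Miranda \cite{mi} found a surface with
$K^2=\chi=1$ and non-reduced Picard scheme for $p=5$.
For any fixed $K^2$, only finitely many characteristics occur
\cite{l3}. The last result rests on boundedness of moduli, and gives
no information when $K^2$ grows.

Our main theorem treats all slopes below the {\em Severi line}
$K^2=4\chi$. Its bound on the characteristic is explicit and
uniform in $\chi$.

\begin{Theoremx}
 Let $0<\eps<4$, and let $X$ be a minimal surface of general type over
 an algebraically closed field of characteristic $p$, where
 $$
  K_X^2\,\leq\,(4-\eps)\,\chi(\OO_X)
  \quad\mbox{ and }\quad p\,>\,(4000/\eps)^8 .
 $$
 Then the Picard scheme of $X$ is reduced, and $\NS(X)$ has no
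 $p$-torsion. Moreover, $H^1(X,\cL^{-1})=0$ for every nef and big
 invertible sheaf $\cL$.
\end{Theoremx}

For every $p\geq5$ there are surfaces with non-reduced Picard schemes
whose slopes tend to $4$. This determines the threshold in large
characteristic.

\begin{Corollaryx}
 For $p\geq5$, let $s(p)$ be the infimum of $K^2/\chi$ over all minimal
 surfaces of general type in characteristic $p$ with $\chi>0$ and
 non-reduced Picard scheme. Then
 $$
   4-4000\,p^{-1/8}\,\leq\,s(p)\,\leq\,4 .
 $$
\end{Corollaryx}

There is a parallel with the Severi inequality $K^2\geq4\chi$ for
surfaces of maximal Albanese dimension, proved by Pardini \cite{pa}
and, in positive characteristic, by Yuan and Zhang \cite{yz}.
Their proofs use an infinite tower of \'etale covers, together with
pencils that come from the Albanese variety.
A non-reduced Picard scheme supplies only a finite torsor, and the
Albanese variety may well be zero.

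Liedtke \cite{l2} bounded $p$ for Godeaux surfaces by proving
Noether's inequality on the singular total space of such a torsor.
We use this technique as well. Since Noether's inequality has slope
$2$, we need the following replacement.

\begin{Theoremx}
 Let $m\geq2$ be an integer, and let $Y$ be an integral projective
 Gorenstein surface in characteristic zero or $p\geq m^2$.
 If $K_Y$ is nef and has Seshadri constant at least $m^2$ at some
 smooth point, then
 $$
   4\,\chi(\OO_Y)\,\leq\,\Big(1+\frac{480}{m}\Big)\,K_Y^2 .
 $$
\end{Theoremx}

It was Reid \cite{re} who proposed to study the region $K^2<4\chi$
through the quadrics that contain the canonical image.
Such a quadric defines a periodic complex, and Riemann--Roch bounds
$4\chi-K^2$ by the size of its kernels (Section \ref{complexsection}).
We show that these kernels are small for a general quadric by
degenerating to monomials (Sections \ref{monomialsection} and
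\ref{noethersection}). The applications and examples follow in
Sections \ref{picardsection} and \ref{examplesection}.

We have made no attempt to optimise the exponent $8$ or the constant
$4000$, and we do not know whether the bound on $p$ can be chosen
independently of $\eps$.

\section{A periodic complex}
\label{complexsection}

Throughout, $k$ is an algebraically closed field, and surfaces are
integral and projective over $k$.
In this section we attach a number to every quadratic relation among
canonical forms, and show that it controls $4\chi-K^2$.
\medskip

Let $R$ be a commutative $k$-algebra and $V\subseteq R$ a subspace with
basis $e_1,\dots,e_r$. A {\em relation} is an element of the kernel of
the multiplication map $V\otimes V\to R$.
On the exterior algebra $\Lambda V$, let $\lambda_i$ be left
multiplication by $e_i$, and let $\iota_i$ be contraction with the
$i$-th vector of the dual basis.
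Given a relation $b=\sum b_{ij}\,e_i\otimes e_j$, we define $R$-linear
endomorphisms of $\Lambda V\otimes R$ by
$$
 \partial\,:=\,\sum_i\iota_i\otimes e_i,\qquad
 \beta\,:=\,\sum_{i,j}b_{ij}\,\lambda_i\otimes e_j,\qquad
 D_b\,:=\,\partial+\beta .
$$
They do not depend on the basis. From $\partial^2=\beta^2=0$ and
$\partial\beta+\beta\partial=\sum b_{ij}e_ie_j=0$ we get $D_b^2=0$.
This is the usual matrix factorisation of a quadric by a Clifford
module, cf. \cite{beh}.
We write $D_b^t$ for the transposed endomorphism of
$(\Lambda V)^\ast\otimes R$.

\begin{Definition}
 The {\em defect} of $b$ is
 $$
  \delta(V,b)\,:=\,2^{-r}\Big(
  \dim\ker\big(D_b|_{\Lambda V\otimes V}\big)\,+\,
  \dim\ker\big(D_b^t|_{(\Lambda V)^\ast\otimes V}\big)\Big).
 $$
\end{Definition}

Note that $\delta(V,b)\leq2\dim V$.

\begin{Proposition}
 \label{rr}
 Let $Y$ be a Gorenstein surface with $\omega_Y$ nef and
 $V:=H^0(\omega_Y)\neq0$. Regard $V$ as a subspace of the canonical
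 ring. Then every relation $b$ satisfies
 $$
   4\,\chi(\OO_Y)-K_Y^2\,\leq\,8\,\delta(V,b).
 $$
\end{Proposition}

\begin{proof}
Put $C:=\Lambda V$, $n:=\dim C$ and $N:=K_Y^2$, and denote the twist by
$\omega_Y^{\otimes j}$ by $(j)$. The operator $D_b$ defines a complex
$$
 \cdots\,\to\,C\otimes\OO_Y(-1)\,\to\,C\otimes\OO_Y\,\to\,
 C\otimes\OO_Y(1)\,\to\,\cdots
$$
It is exact wherever $e_1$ does not vanish, because
$D_b\lambda_1+\lambda_1D_b=e_1$.
Let $\cI\subseteq\cZ\subseteq C\otimes\OO_Y$ be the image and the
kernel. Both have generic rank $n/2$. Hence
$$
 P(j):=\chi(\cZ(j))=\tfrac{nN}{4}j^2+a_1j+a_0,\qquad
 Q(j):=\chi(\cI(j))=\tfrac{nN}{4}j^2+a_1'j+a_0'
$$
for suitable constants. The support of $\cZ/\cI$ has dimension at most
one and $\omega_Y$ is nef, so $a_1\geq a_1'$.
The sequence $0\to\cZ\to C\otimes\OO_Y\to\cI(1)\to0$ and the equality
$\chi(\omega_Y)=\chi(\OO_Y)$ give
$$
 P(j)+Q(j+1)\,=\,n\Big(\chi(\OO_Y)+\frac{j(j-1)}{2}N\Big).
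$$
Comparing linear terms, we find $a_1+a_1'=-nN$, and thus
$a_1\geq-nN/2$. Setting $j=0$ we obtain
\begin{equation}
 \label{lower}
 P(1)+Q(1)\,=\,n\chi(\OO_Y)+P(1)-P(0)\,\geq\,
 n\Big(\chi(\OO_Y)-\frac N4\Big).
\end{equation}

Now $H^0(\cI(1))\subseteq H^0(\cZ(1))=\ker(D_b|_{C\otimes V})$.
By Serre duality,
$$
 h^2(\cZ(1))\,\leq\,h^2(\cI(1))\,=\,\dim{\rm Hom}(\cI(1),\omega_Y).
$$
A homomorphism $\cI(1)\to\omega_Y$ is determined by the composite
$\varphi:C\otimes\OO_Y\to\cI(1)\to\omega_Y$. This is an element of
$C^\ast\otimes V$ with $\varphi\circ D_b=0$.
Therefore $P(1)$ and $Q(1)$ are both at most $n\,\delta(V,b)$, and the
assertion follows from (\ref{lower}).
\end{proof}

\section{Monomial degenerations}
\label{monomialsection}

We now estimate defects for subspaces of $k[[x,y]]$.
The plan is to replace $V$ by a space of monomials, to cut the set of
exponents into squares, and to compute on $\PP^1$ for each square.
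Similar degenerations and cuts are used in interpolation problems, see
\cite{du} and \cite{it}.
A relation among the monomials need not lift to $V$, so we have to
keep track of those that do.
\medskip

A {\em system} $(V,L)$ consists of a finite-dimensional subspace
$V\subset k[[x,y]]$ and a vector space $L$ of relations.
Its {\em codimension} is that of $L$ in $V\otimes V$, and we put
$$
 \delta(V,L)\,:=\,\min_{b\in L}\,\delta(V,b).
$$
These two numbers do not change if we multiply $V$ by a monomial or
rescale the variables. For $V\subset k[x,y]$ we may also translate the
variables.

For $u\in\NN^2$ we write $z^u:=x^{u_1}y^{u_2}$, and for a finite set
$A\subset\NN^2$ we let $V_A$ be the span of the $z^u$ with $u\in A$.
A system $(V_A,L)$ is called {\em monomial} if $L$ is $\ZZ^2$-graded.
Its {\em restriction} to $B\subseteq A$ is
$(V_B,L_B)$ with $L_B:=L\cap(V_B\otimes V_B)$.

\begin{Lemma}
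 \label{initial}
 Give $x$ and $y$ non-negative integral weights, and let $\ini V$ be
 the span of the lowest weight parts of the elements of $V$.
 For every system $(V,L)$ there is a system $(\ini V,L_0)$ of the same
 codimension with
 $$
   \delta(V,L)\,\leq\,\delta(\ini V,L_0).
 $$
 If $\ini V$ is spanned by monomials, this system can be chosen to be
 monomial.
\end{Lemma}

\begin{proof}
Let $w_x,w_y$ be the weights. Choose a basis $e_i$ of $V$ whose lowest
weight parts, of weights $w_i$, form a basis of $\ini V$, and put
$e_i(t):=t^{-w_i}e_i(t^{w_x}x,t^{w_y}y)$.
For $t\neq0$, the matrices $(t^{w_i+w_j}b_{ij})$ with $b\in L$ form a
space $L_t$ of relations among the $e_i(t)$. The resulting system has
the same defect as $(V,L)$.

Let $L_0$ be the limit of $L_t$ in the Grassmannian. It is graded by
weight, and consists of relations among the $e_i(0)$.
Every $b_0\in L_0$ extends to a family $b_t\in L_t$.
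The matrix entries of $D_{b_t}$ and of its transpose are then regular
functions of $t$, so the kernels for general $t$ are no larger than
those for $t=0$. This proves the inequality.

If $\ini V=V_A$, we repeat the construction with weights that separate
the points of $A+A$.
\end{proof}

\begin{Lemma}
 \label{cut}
 Let $(V_A,L)$ be a monomial system. Suppose that a horizontal or
 vertical line without lattice points divides $A$ into $B$ and $B'$.
 Then
 $$
   \delta(V_A,L)\,\leq\,\delta(V_B,L_B)+\delta(V_{B'},L_{B'}).
 $$
\end{Lemma}

\begin{proof}
We may assume that the line is $2u_1=h$ with $h$ odd.
The function $\phi(u):=|2u_1-h|$ is convex, and affine on each side of
the line. Thus, for $u,v\in A$, the integer
$$
 \gamma(u,v)\,:=\,\phi(u)+\phi(v)-2\phi\big(\tfrac{u+v}{2}\big)
$$
is non-negative. It is zero exactly if $u$ and $v$ lie on the same side.

Let $b$ be the sum of two relations of minimal defect in $L_B$ and
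$L_{B'}$, and write $D_b=\sum_{v\in A}T_v\otimes z^v$.
Since $L_B$ and $L_{B'}$ are graded, the matrix
$b(t):=(t^{\phi(u)+\phi(v)}b_{uv})$ belongs to $L$.
Conjugation by the automorphism of $\Lambda V_A$ induced by
$z^u\mapsto t^{-\phi(u)}z^u$ turns $D_{b(t)}$ into
$\sum_v t^{\phi(v)}T_v\otimes z^v$.

We use the basis $t^{\phi(u)}z^u$ of $V_A$ in the source and the basis
$t^{2\phi(s/2)}z^s$ of $V_{A+A}$ in the target.
Then the block that leads from $u$ to $u+v$ is $t^{\gamma(u,v)}T_v$.
At $t=0$ we obtain the direct sum of the operator
$\sum_{v\in B}T_v\otimes z^v$ on $\Lambda V_A\otimes V_B$ and its
analogue for $B'$.
As $\Lambda V_A=\Lambda V_B\otimes\Lambda V_{B'}$, the first summand
consists of $2^{|B'|}$ copies of the operator of the chosen relation in
$L_B$, and likewise for the second.
The same holds for the transposed operators, and we conclude by
semicontinuity.
\end{proof}

The next lemma is the heart of the estimate. A square of side $m$ has
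$m^2$ monomials, but its defect is bounded in terms of $m$ and of the
codimension in a single degree.

\begin{Lemma}
 \label{square}
 Let $m\geq2$ and $A=\{0,\dots,m-1\}^2$, and let $(V_A,L)$ be a
 monomial system. Let $c'$ be the codimension of $L$ in the part of
 $V_A\otimes V_A$ of $y$-degree $m-1$. Then
 $$
   \delta(V_A,L)\,\leq\,2m+2c' .
 $$
\end{Lemma}

\begin{proof}
Put $a:=m-1$ and
$U:=\langle1,x,\dots,x^a\rangle=H^0(\PP^1,\OO(a))$.
The space $L':=L\cap(U\otimes y^aU)$ has dimension at least
$(a+1)^2-c'$. If $L'=0$, then $\delta(V_A,L)\leq2m^2\leq2c'$.
So we assume $L'\neq0$.

The kernel $\cM$ of the evaluation map $U\otimes\OO\to\OO(a)$ is
isomorphic to $\OO(-1)^a$. Dropping the factor $y^a$, we view $L'$ as a
subspace of $H^0(\cM(a))=k^a\otimes H^0(\OO(a-1))$, that is, as a space
of $a\times a$ matrices. Let $b\in L'$ have maximal rank $\rho$.
By Flanders' theorem \cite{fl}, a space of $a\times a$ matrices of rank
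at most $\rho$ over an infinite field has dimension at most $a\rho$.
Hence
\begin{equation}
 \label{rank}
   a\,(a-\rho+1)\,\leq\,c' .
\end{equation}

Rescaling the generators of $\Lambda V_A$ that do not lie in $U$
multiplies the corresponding terms of $\partial$ by a parameter, and
leaves the other terms of $D_b$ unchanged.
By semicontinuity we may omit those terms.
What remains is a direct sum of $2^{m^2-m}$ copies of the operator
$$
   \partial_U+y^a\beta_U\quad\mbox{ on }\quad\Lambda U\otimes V_A .
$$
Here, $\partial_U$ is the Koszul differential of $U$, and $\beta_U$ is
exterior multiplication by $b\in H^0(\cM(a))$.
Write an element of the kernel as $\sum_{j=0}^af_jy^j$ with
$f_j\in\Lambda U\otimes U$.
The condition $f_a=0$ has codimension at most $m2^m$. If it holds,
then comparing $y$-degrees shows that every $f_j$ lies in
$$
  W\,:=\,\{f\in\Lambda U\otimes U\,:\,\partial_Uf=\beta_Uf=0\}.
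$$
The same argument applies to the transposed operator, with the
analogous space $W^t$. Thus
\begin{equation}
 \label{rows}
  \delta(V_A,L)\,\leq\,2m+2^{-m}a\,(\dim W+\dim W^t).
\end{equation}

Let $\OO(-e)\subseteq\cM$ be the saturation of $b:\OO(-a)\to\cM$, and
let $\cM':=\cM/\OO(-e)$, a vector bundle of rank $a-1$.
The map $b$ factors through a direct summand $\OO(-1)^\rho$, and its
$\rho$ components are linearly independent. So
$$
 \cM'\,\cong\,\OO(-1)^{a-\rho}\oplus\cM'',\qquad
 \cM'':=\OO(-1)^\rho/\OO(-e),
$$
where $\cM''(1)$ is globally generated and its dual has no sections.
Therefore $\cM''$ is a sum of line bundles of non-negative degrees, of
total degree $e-\rho$. It follows that $\Lambda\cM'$ is a sum of
$2^{a-1}$ line bundles whose degrees lie between $\rho-a$ and $e-\rho$.

The map $\partial_U:\Lambda U\otimes\OO\to\Lambda U\otimes\OO(a)$ has
kernel $\Lambda\cM$ and image $(\Lambda\cM)(a)$.
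The kernel of $\beta_U$ on $\Lambda\cM$ is $(\Lambda\cM')(-e)$. Hence
$W=H^0((\Lambda\cM')(a-e))$.
Next, the kernel of the surjection
$$
 \Lambda U\otimes\OO\,\to\,(\Lambda\cM)(a)\,\to\,(\Lambda\cM')(a)
$$
is generically the sum of the images of $\partial_U$ and $\beta_U$.
An element of $W^t$ is a map $\Lambda U\otimes\OO\to\OO(a)$ that kills
both images, so $W^t\subseteq H^0((\Lambda\cM')^\vee)$.
In both cases all line bundles that occur have degree at most $a-\rho$.
Thus $W$ and $W^t$ have dimension at most $2^{a-1}(a-\rho+1)$.
Now (\ref{rank}) and (\ref{rows}) give
$\delta(V_A,L)\leq2m+c'/2$.
\end{proof}

\begin{Proposition}
 \label{box}
 Let $m\geq2$ and $\ell:=m^2$, and assume that $k$ has characteristic
 zero or $p\geq\ell$. Let $(V_A,L)$ be a monomial system of
 codimension $c$ with $A\subseteq\{0,\dots,\ell-1\}^2$. Then
 $$
   \delta(V_A,L)\,\leq\,\frac{2|A|+2c+6\ell^2}{m}.
 $$
\end{Proposition}

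\begin{proof}
For distinct integers $n_0,\dots,n_{w-1}$ in $[0,\ell-1]$ we have
$$
 \det\left(\binom{n_i}{j}\right)_{0\leq i,j<w}\,=\,
 \frac{\prod_{i<j}(n_j-n_i)}{\prod_{j<w}j!}\,,
$$
which is non-zero in $k$. So the span of the $(1+x)^{n_i}$ contains
polynomials of each of the orders $0,\dots,w-1$ at $x=0$.
We substitute $x\mapsto x+1$ and apply Lemma \ref{initial} with weights
$(1,0)$. This replaces every row of $A$ by an initial interval with the
same number of points. Then we do the same with the columns.
We may therefore assume that $A$ is a staircase: if $u\in A$ and
$v\in\NN^2$ satisfies $v\leq u$ in both coordinates, then $v\in A$.

For $0\leq h<m$, consider the squares
$(im,\,jm+h)+\{0,\dots,m-1\}^2$ with $i,j\in\ZZ$.
Call a square {\em full} if it is contained in $A$.
A point $u\in A$ lies in a full square if $u_2\geq m$ and
$u+(m,m)\in A$. The first condition fails for at most $\ell m$ points.
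The second fails for at most $m$ points on each of fewer than $2\ell$
diagonals. So at most $3\ell m$ points of $A$ lie outside the full
squares.

For a full square $Q$, let $c'_Q$ be the number that Lemma \ref{square}
attaches to the restricted system, translated to the origin.
Let $c_j$ be the codimension of $L$ in $y$-degree $j$, so that
$\sum c_j=c$. Since $L$ is graded and the sets $Q+Q$ are disjoint, the
$c'_Q$ of the full squares with bottom row $j$ add up to at most
$c_{2j+m-1}$. Averaging over $h$, we find a grid with
$\sum_Qc'_Q\leq c/m$.

We cut along this grid using Lemma \ref{cut}. There are at most
$|A|/m^2$ full squares, to which we apply Lemma \ref{square}.
On the other squares we use the bound $\delta\leq2\dim V$. Altogether,
$$
 \delta(V_A,L)\,\leq\,2m\cdot\frac{|A|}{m^2}+\frac{2c}{m}+6\ell m .
 \qedhere
$$
\end{proof}

\section{An inequality of Noether type}
\label{noethersection}

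In this section we prove the second theorem of the introduction.
We then deduce that a Gorenstein surface of large degree and slope
bounded away from $4$ from below is fibred by curves of small degree.

\begin{Theorem}
 \label{noether}
 Let $m\geq2$ and $\ell:=m^2$, and assume that $k$ has characteristic
 zero or $p\geq\ell$. Let $Y$ be a Gorenstein surface with $\omega_Y$
 nef, and let $\sigma$ be the blow-up of a smooth point $o\in Y$, with
 exceptional curve $E$. If $\sigma^\ast K_Y-\ell E$ is nef, then
 $$
   4\,\chi(\OO_Y)\,\leq\,\Big(1+\frac{480}{m}\Big)\,K_Y^2 .
 $$
\end{Theorem}

\begin{proof}
We may assume that $k$ is uncountable.
Put $N:=K_Y^2$. Nefness gives $N\geq\ell^2\geq16$.
If $V:=H^0(\omega_Y)$ is zero, then $\chi(\OO_Y)\leq1$ and we are done.

Otherwise, we choose coordinates $x,y$ at $o$ and a local generator of
$\omega_Y$. This embeds each $H^0(\omega_Y^{\otimes n})$ into
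$k[[x,y]]$. For a non-zero power series $s$, let $\nu(s)\in\NN^2$ be
the exponent of the term of least $x$-degree in its leading form.
Let $\Delta$ be the closed convex hull of all $\nu(s)/n$ with $n\geq1$
and $0\neq s\in H^0(\omega_Y^{\otimes n})$.
Up to a unimodular transformation, $\Delta$ is the Okounkov body of the
nef and big divisor $\sigma^\ast K_Y$ for a flag consisting of $E$ and
a point on it. Hence $\Delta$ has area $N/2$ by \cite[Theorem A]{lm}.

If $s\in H^0(\omega_Y^{\otimes n})$ has order $e$ at $o$, then
$(n\sigma^\ast K_Y-eE)(\sigma^\ast K_Y-\ell E)\geq0$, that is,
$e\leq nN/\ell$. So $\Delta\subseteq[0,N/\ell]^2$.

Let $A:=\nu(V\setminus0)\subset\Delta$, and let $L$ be the space of all
relations of $V$. Its codimension $c$ is at most
$h^0(\omega_Y^{\otimes2})$, hence at most the number of lattice points
in $2\Delta$. Comparing with the areas of $\Delta+[0,1]^2$ and
$2\Delta+[0,1]^2$, we get
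$$
 |A|+c\,\leq\,\Big(\frac N2+\frac{2N}{\ell}+1\Big)+
 \Big(2N+\frac{4N}{\ell}+1\Big)\,\leq\,\frac92N .
$$
For the weights $(M+1,M)$ with $M\gg0$ we have $\ini V=V_A$.
By Lemma \ref{initial}, there is a monomial system $(V_A,L_0)$ of
codimension $c$ with $\delta(V,L)\leq\delta(V_A,L_0)$.

We divide $\NN^2$ into boxes of size $\ell\times\ell$, and let $\tau$
be the number of boxes that meet $A$. These boxes lie in
$\Delta+[-\ell,\ell]^2$, so
$$
 \tau\ell^2\,\leq\,\frac N2+4\ell\cdot\frac N\ell+4\ell^2
 \,\leq\,\frac{17}{2}N .
$$
The codimensions of the restrictions of $(V_A,L_0)$ to the boxes add up
to at most $c$, because $L_0$ is graded.
Lemma \ref{cut} and Proposition \ref{box} now yield
$$
 \delta(V,L)\,\leq\,\frac{2|A|+2c+6\tau\ell^2}{m}\,\leq\,\frac{60N}{m},
$$
and Proposition \ref{rr} finishes the proof.
\end{proof}

For the rest of the article we fix $0<\eps<4$ and put
$$
   m\,:=\,\lceil1920/\eps\rceil,\qquad \ell\,:=\,m^2 .
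$$
Since $m\leq2000/\eps$, the condition $p>(4000/\eps)^8$ implies
\begin{equation}
 \label{large}
   p\,>\,256\,\ell^4 .
\end{equation}
A {\em fibration} is a morphism $f$ from a smooth surface to a smooth
curve with $f_\ast\OO=\OO$. Its general fibre is integral
\cite[Corollary 7.3]{ba}.
Over the complex numbers, small Seshadri constants are known to produce
fibrations, see \cite{hk}. For the canonical class, the adjunction
formula gives an argument that also works in positive characteristic.

\begin{Proposition}
 \label{pencil}
 Let $k$ be uncountable, of characteristic zero or $p\geq\ell$.
 Let $Y$ be a Gorenstein surface with $\omega_Y$ nef and
 $$
   18\,\ell^4\,\leq\,K_Y^2\,\leq\,(4-\eps)\,\chi(\OO_Y).
 $$
 Let $\tilde Y$ be the minimal resolution of the normalisation of $Y$,
 and let $H$ be the pull-back of $K_Y$. Then $\tilde Y$ has a fibration
 whose general fibre $\Gamma$ satisfies $H\Gamma<3\ell^2$.
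\end{Proposition}

\begin{proof}
We have $(1+480/m)(4-\eps)\leq4-\eps^2/4<4$.
So the nefness hypothesis of Theorem \ref{noether} fails at every
smooth point $o$ of $Y$. Hence there is an integral curve
$\Gamma\subset\tilde Y$, of some multiplicity $e\geq1$ at $o$, with
$H\Gamma<\ell e$.

By the conductor formula and the minimality of the resolution,
$H-K_{\tilde Y}$ is represented by an effective divisor that lies over
the singular locus of $Y$. Thus $K_{\tilde Y}\Gamma\leq H\Gamma$.
The Hodge index theorem gives
$\Gamma^2\leq(H\Gamma)^2/K_Y^2\leq e^2/2$, and by adjunction
$$
 e(e-1)\,\leq\,2p_a(\Gamma)\,<\,\frac{e^2}{2}+\ell e+2 .
$$
This forces $e\leq3\ell$, so $H\Gamma<3\ell^2$.
Using the index theorem once more, we obtain
$\Gamma^2<9\ell^4/K_Y^2<1$.

These curves cover a dense open subset of $\tilde Y$, so there are
uncountably many of them. Infinitely many are therefore numerically
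equivalent. Since $\Gamma^2\leq0$, they are pairwise disjoint.
By \cite[Theorem 1.1]{bps}, all but finitely many members of an
infinite set of disjoint connected curves on a smooth surface are
supports of fibres of one fibration. Its general fibre is integral, and
hence numerically equivalent to these curves.
\end{proof}

\begin{Remark}
 For smooth complex $Y$, the existence of such a pencil of bounded
 genus is the content of the conjecture in \cite[(0.0)]{re}.
 Below we need it for surfaces that may be singular along curves.
\end{Remark}

\section{Torsors and Picard schemes}
\label{picardsection}

Let $X$ be a minimal surface of general type in characteristic $p>0$.
We apply Proposition \ref{pencil} to torsors over $X$, and show that
below the Severi line they are trivial along the fibres of a pencil if
$p$ is large. This will imply that the Picard scheme is reduced.
\medskip

Let $F$ denote the action of Frobenius on $H^1(\OO_X)$.
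This space is spanned by the classes that are fixed by $F$ together
with those that are killed by a power of $F$.
A cocycle $(v_{ij})$ for a class $v$ defines an affine line bundle over
$X$, with local coordinates $t_i$ that satisfy $t_i-t_j=v_{ij}$.
We use three kinds of finite flat covers $\pi:Y\to X$, and denote the
degree by $d$.
\begin{enumerate}
 \item Suppose $F^nv=0$ and $F^{n-1}v\neq0$ for some $n\geq1$. Put
  $d:=p^n$ and write $v_{ij}^d=g_i-g_j$. The equations $t_i^d=g_i$
  define an $\alpha_{p^n}$-torsor.
 \item Suppose $Fv=v\neq0$, and write $v_{ij}^p-v_{ij}=g_i-g_j$.
  The equations $t_i^p-t_i=g_i$ define a $\ZZ/p\ZZ$-torsor.
 \item Suppose that $\cL\in\Pic(X)$ has order $p$. The $p$-th root of a
  nowhere vanishing section of $\cL^{\otimes p}$ defines a
  $\mu_p$-torsor.
\end{enumerate}
For $d=p$, the following lemma can be found in \cite[Section I]{ek} and
\cite[Section 2]{l2}. We have to allow $n>1$, since the tangent space
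of the Picard variety may contain the whole kernel of $F$.

\begin{Lemma}
 \label{torsor}
 In each case, $Y$ is an integral Gorenstein surface, $\omega_Y$ is
 numerically equivalent to $\pi^\ast\omega_X$, and
 $$
   K_Y^2\,=\,d\,K_X^2,\qquad\chi(\OO_Y)\,=\,d\,\chi(\OO_X).
 $$
 The pull-back of $v$, resp. $\cL$, to $Y$ is trivial.
\end{Lemma}

\begin{proof}
In the first two cases, $Y$ is cut out by a global function on an
affine line bundle with trivial relative canonical sheaf. So it is
Gorenstein with $\omega_Y\cong\pi^\ast\omega_X$. The degree in $t_i$
filters $\pi_\ast\OO_Y$ with quotients $\OO_X$.
In the third case, $Y$ is a divisor in the total space of $\cL$, with
$\omega_Y\cong\pi^\ast(\omega_X\otimes\cL^{-1})$ and
$\pi_\ast\OO_Y=\bigoplus_{i=0}^{p-1}\cL^{-i}$.
This gives the invariants, and the last assertion is clear from the
construction.

Since $\pi$ is flat, it remains to see that its generic fibre is the
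spectrum of a field. In the first case, if one $g_i$ were a $p$-th
power in $k(X)$, then all of them would be, say $g_i=h_i^p$.
The $h_i$ would be regular by normality, and
$v_{ij}^{d/p}=h_i-h_j$ would contradict $F^{n-1}v\neq0$.
Thus $t_i^d-g_i$ is irreducible.
In the other two cases, a reducible equation would give a section of
$\pi$, again by normality. Then $v$, resp. $\cL$, would be trivial.
\end{proof}

\begin{Proposition}
 \label{trivial}
 Assume that $k$ is uncountable, that
 $K_X^2\leq(4-\eps)\chi(\OO_X)$, and that $p>(4000/\eps)^8$.
 Let $v$, resp. $\cL$, be as in one of the three cases above.
 Then there are a sequence of blow-ups $X'\to X$ and a fibration
 $f:X'\to B$ with the following properties:
 the general fibre $C$ is smooth of genus $g$ with $0<2g-2<p$, and the
 pull-back of $v$, resp. $\cL$, to $C$ is trivial.
\end{Proposition}

\begin{proof}
By Lemma \ref{torsor} and (\ref{large}), Proposition \ref{pencil}
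applies to $Y$. Let $\tilde Y\to B'$ be the resulting fibration, with
general fibre $\Gamma$.

We claim that $k(B')\cap k(X)$ has transcendence degree one over $k$.
If $\pi$ is purely inseparable, this field contains $k(B')^d$.
Otherwise $\tilde Y=Y$ is an \'etale Galois cover of $X$.
For a translate $\Gamma'$ of $\Gamma$, the index theorem gives
$$
 2\,(\Gamma\Gamma')\,K_Y^2\,=\,(\Gamma+\Gamma')^2K_Y^2\,\leq\,
 (2K_Y\Gamma)^2\,<\,36\,\ell^4 .
$$
So $\Gamma\Gamma'=0$. Thus the Galois group preserves the fibration and
the field $k(B')$, and the claim follows.

The field $k(B')\cap k(X)$ is algebraically closed in $k(X)$.
It therefore defines a fibration $f:X'\to B$ on a blow-up of $X$.
Let $C$ be a general fibre and $C_0$ its image in $X$.
Then $C_0$ is the image of a general $\Gamma$, and $K_XC_0>0$ because
$C_0$ moves. The degree of $\Gamma\to C_0$ is a power of $p$, and
$$
 \deg(\Gamma\to C_0)\cdot K_XC_0\,=\,H\Gamma\,<\,3\ell^2\,<\,p .
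$$
Hence $\Gamma\to C_0$ is birational, and $K_XC_0\leq3\ell^2-1$.

Let $e_i$ be the multiplicities of $C_0$ at the centres of the
blow-ups. From $C^2=0$ we get $\sum e_i^2=C_0^2\leq(K_XC_0)^2$.
So the arithmetic genus $g$ of $C$ satisfies
$$
 0\,<\,2g-2\,=\,K_XC_0+\sum e_i\,\leq\,K_XC_0+(K_XC_0)^2\,<\,9\ell^4 .
$$
In particular $p>2g+1$, and then the general fibre of $f$ is smooth by
Tate's theorem on genus change \cite{ta}.
The inverse of the birational map from $\Gamma$ to $C$ is therefore a
morphism. Thus $C\to X$ factors through $Y$, where $v$, resp. $\cL$, is
trivial.
\end{proof}

\begin{Theorem}
 \label{main}
 Let $X$ be a minimal surface of general type with
 $K_X^2\leq(4-\eps)\chi(\OO_X)$ in characteristic $p>(4000/\eps)^8$.
 Then $\Pic(X)$ is reduced, and $\NS(X)$ has no $p$-torsion.
\end{Theorem}

\begin{proof}
Both assertions can be checked after enlarging $k$, so we may assume
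that $k$ is uncountable.
The tangent space of $\Pic(X)$ at the origin is $H^1(\OO_X)$.
For the first assertion it suffices to show that every class $v$ as in
case (1) or (2) is tangent to $\Pic^0(X)_{\rm red}$.

Take $f:X'\to B$ as in Proposition \ref{trivial}. Blowing up changes
neither $H^1(\OO)$ nor $\Pic^0$. The multiplicity of every fibre of $f$
divides $2g-2$, and so it is prime to $p$.
By \cite[Th\'eor\`eme 7.2.1]{ra1}, this implies that $f$ is
cohomologically flat, that is, $R^1f_\ast\OO_{X'}$ is locally free.
The section of this sheaf defined by $v$ vanishes at a general point of
$B$, hence everywhere. By the Leray spectral sequence,
$v\in f^\ast H^1(\OO_B)$.
Now $\Pic^0(B)$ is smooth, so $f^\ast:\Pic^0(B)\to\Pic^0(X)$ factors
through $\Pic^0(X)_{\rm red}$. This proves the first assertion.

Suppose that $\NS(X)$ has an element of order $p$.
As $\Pic^0(X)(k)$ is divisible, this element is the class of an
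invertible sheaf $\cL$ of order $p$.
Take $f:X'\to B$ as in Proposition \ref{trivial} for $\cL$.
Then $\cL$ is trivial on the generic fibre, so its pull-back to $X'$ is
$\OO_{X'}(D)$ for a divisor $D$ supported on fibres.
Since $D$ is numerically trivial, Zariski's lemma shows that it is a
rational combination of fibres. The denominators divide the
multiplicities of these fibres. Hence $(2g-2)D$ is the pull-back of a
divisor of degree zero on $B$.
So the class of $\cL$ in $\NS(X)$ is killed by $2g-2$, which is prime
to $p$. This is a contradiction.
\end{proof}

\section{Kodaira vanishing and examples}
\label{examplesection}

We first prove the vanishing theorem stated in the introduction.
Then we show that neither this result nor the reducedness of the Picard
scheme extends beyond the slope $4$.

\begin{Theorem}
 Under the assumptions of Theorem \ref{main}, we have
 $H^1(X,\cL^{-1})=0$ for every nef and big invertible sheaf $\cL$.
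\end{Theorem}

\begin{proof}
Again, we may assume that $k$ is uncountable.
By \cite{le}, we have $H^1(\cL^{-n})=0$ for $n\gg0$.
If $H^1(\cL^{-1})\neq0$, there is thus a positive power $\cM$ of $\cL$
for which Frobenius $H^1(\cM^{-1})\to H^1(\cM^{-p})$ is not injective.
The exact sequence $0\to\OO_X\to F_\ast\OO_X\to F_\ast\Omega_X^1$ then
yields an injection $\cM^{\otimes p}\to\Omega^1_X$.

Suppose $K_X^2\geq18\ell^4$. By Proposition \ref{pencil}, $X$ has a
fibration whose general fibre $C$ has genus $g$ with $2g-2<3\ell^2$.
This fibre is smooth by \cite{ta}, and $\Omega^1_X|_C$ is an extension
of $\omega_C$ by $\OO_C$. We get
$p\leq\deg\cM^{\otimes p}|_C\leq2g-2$, contradicting (\ref{large}).

Suppose $K_X^2<18\ell^4$. By \cite{ek}, the system $|5K_X|$ defines a
birational morphism onto its image in a projective space $\PP$.
As $\Omega^1_\PP(2)$ is globally generated, $\Omega^1_X(10K_X)$ is
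generically generated by global sections.
So every torsion-free quotient of $\Omega^1_X$ of rank one has
$K_X$-degree at least $-10K_X^2$, and every invertible subsheaf has
$K_X$-degree at most $11K_X^2$. Hence $p\leq11K_X^2<198\,\ell^4$, which
again contradicts (\ref{large}).
\end{proof}

Together with Theorem \ref{main}, the next result proves the corollary
of the introduction.

\begin{Proposition}
 In every characteristic $p\geq5$ there is a sequence of smooth
 surfaces with ample canonical class and non-reduced Picard scheme, for
 which $K^2/\chi$ tends to $4$. There is also such a sequence with the
 failure of Kodaira vanishing in place of non-reducedness.
\end{Proposition}

\begin{proof}
Let $S$ be a smooth surface with a very ample divisor $H$.
Let $\pi:X_n\to S$ be the double cover branched along a smooth member
of $|2nH|$, with $\pi_\ast\OO_{X_n}=\OO_S\oplus\OO_S(-nH)$.
Then $K_{X_n}=\pi^\ast(K_S+nH)$ is ample for $n\gg0$, and
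$$
 K_{X_n}^2\,=\,2n^2H^2+O(n),\qquad
 \chi(\OO_{X_n})\,=\,\tfrac12n^2H^2+O(n).
$$
The pull-back $\Pic(S)\to\Pic(X_n)$ followed by the norm is
multiplication by $2$. So the norm is surjective on tangent spaces.
If $\Pic(X_n)$ is reduced, the norm factors through
$\Pic(S)_{\rm red}$, and then $\Pic(S)$ is reduced as well.
For the first assertion we may thus take for $S$ one of Serre's
surfaces \cite{se}.

For the second, let $S$ be one of Raynaud's surfaces \cite{ra2}, which
carry an ample $\cL$ with $H^1(S,\cL^{-1})\neq0$.
This group is a direct summand of $H^1(X_n,\pi^\ast\cL^{-1})$.
\end{proof}

\begin{Remark}
 Theorem \ref{main} has no counterpart for global $1$-forms, as
 Szpiro's Frobenius pull-backs \cite{sz} show.
 For odd $p$, a Lefschetz pencil of curves of bidegree $(2,3)$ on
 $\PP^1\times\PP^1$ defines a genus $2$ fibration with $20$ nodal
 fibres. We pull it back along the Frobenius morphism of $\PP^1$ of
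 degree $q=p^n\geq20$, and resolve the singularities $xy=t^q$.
 The result is a minimal surface $X$ with a fibration $f:X\to\PP^1$,
 where
 $$
  f_\ast\omega_{X/\PP^1}\cong\OO(q)^2,\qquad K_X^2=4q-8,\qquad
  \chi(\OO_X)=2q-1,\qquad h^1(\OO_X)=0 .
 $$
 Away from the nodes, the base change splits the cotangent sequence of
 $f$. So a section of $f_\ast\omega_{X/\PP^1}$ defines a rational
 $1$-form on $X$. This form is regular if the section vanishes at the
 $20$ critical values, because $t\,dx/x$ is regular on the resolution
 of $xy=t^q$. Hence $h^0(\Omega^1_X)\geq2(q-19)$, although
 $K_X^2<2\chi(\OO_X)$.
\end{Remark}

\begin{thebibliography}{BEH}

\bibitem[Ba]{ba} L.~B\u{a}descu, {\em Algebraic surfaces},
 Universitext, Springer (2001).

\bibitem[BEH]{beh} R.-O.~Buchweitz, D.~Eisenbud, J.~Herzog,
 {\em Cohen--Macaulay modules on quadrics},
 Lecture Notes in Math. 1273, Springer (1987), 58--116.

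\bibitem[BPS]{bps} F.~Bogomolov, A.~Pirutka, A.~Silberstein,
 {\em Families of disjoint divisors on varieties},
 Eur. J. Math. 2 (2016), 917--928.

\bibitem[Du]{du} M.~Dumnicki, {\em Cutting diagram method for systems
 of plane curves with base points}, Ann. Polon. Math. 90 (2007),
 131--143.

\bibitem[Ek]{ek} T.~Ekedahl, {\em Canonical models of surfaces of
 general type in positive characteristic},
 Publ. Math. IH\'ES 67 (1988), 97--144.

\bibitem[Fl]{fl} H.~Flanders, {\em On spaces of linear transformations
 with bounded rank}, J. London Math. Soc. 37 (1962), 10--16.

\bibitem[HK]{hk} J.-M.~Hwang, J.~Keum, {\em Seshadri-exceptional
 foliations}, Math. Ann. 325 (2003), 287--297.

\bibitem[Ig]{ig} J.~Igusa, {\em On some problems in abstract algebraic
 geometry}, Proc. Nat. Acad. Sci. USA 41 (1955), 964--967.

\bibitem[It]{it} A.~Ito, {\em Okounkov bodies and Seshadri constants},
 Adv. Math. 241 (2013), 246--262.

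\bibitem[LM]{lm} R.~Lazarsfeld, M.~Musta\c{t}\u{a}, {\em Convex bodies
 associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42
 (2009), 783--835.

\bibitem[Le]{le} R.~Lewin-M\'en\'egaux, {\em Un th\'eor\`eme
 d'annulation en caract\'eristique positive}, Ast\'erisque 86 (1981),
 35--43.

\bibitem[Li1]{l1} C.~Liedtke, {\em Algebraic surfaces of general type
 with small $c_1^2$ in positive characteristic},
 Nagoya Math. J. 191 (2008), 111--134.

\bibitem[Li2]{l2} C.~Liedtke, {\em Non-classical Godeaux surfaces},
 Math. Ann. 343 (2009), 623--637.

\bibitem[Li3]{l3} C.~Liedtke, {\em A note on non-reduced Picard
 schemes}, J. Pure Appl. Algebra 213 (2009), 737--741.

\bibitem[Mi]{mi} R.~Miranda, {\em Nonclassical Godeaux surfaces in
 characteristic five}, Proc. Amer. Math. Soc. 91 (1984), 9--11.

\bibitem[Pa]{pa} R.~Pardini, {\em The Severi inequality $K^2\geq4\chi$
 for surfaces of maximal Albanese dimension},
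 Invent. Math. 159 (2005), 669--672.

\bibitem[Ra1]{ra1} M.~Raynaud, {\em Sp\'ecialisation du foncteur de
 Picard}, Publ. Math. IH\'ES 38 (1970), 27--76.

\bibitem[Ra2]{ra2} M.~Raynaud, {\em Contre-exemple au ``vanishing
 theorem'' en caract\'eristique $p>0$}, C.~P.~Ramanujam -- a tribute,
 Springer (1978), 273--278.

\bibitem[Re]{re} M.~Reid, {\em Quadrics through a canonical surface},
 Lecture Notes in Math. 1417, Springer (1990), 191--213.

\bibitem[Se]{se} J.-P.~Serre, {\em Sur la topologie des vari\'et\'es
 alg\'ebriques en caract\'eristique $p$}, Symposium internacional de
 topolog\'{\i}a algebraica, Mexico (1958), 24--53.

\bibitem[Sz]{sz} L.~Szpiro, {\em Sur le th\'eor\`eme de rigidit\'e de
 Parsin et Arakelov}, Ast\'erisque 64 (1979), 169--202.

\bibitem[Ta]{ta} J.~Tate, {\em Genus change in inseparable extensions
 of function fields}, Proc. Amer. Math. Soc. 3 (1952), 400--406.

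\bibitem[YZ]{yz} X.~Yuan, T.~Zhang, {\em Relative Noether inequality on
 fibered surfaces}, Adv. Math. 259 (2014), 89--115.

\end{thebibliography}

\end{document}
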